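\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\La}{\Lambda}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tX}{\widetilde X}
\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
\newcommand{\sst}{{\mathrm{ss}}}
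\newcommand{\irr}{{\mathrm{irr}}}
\newcommand{\der}{{\mathrm{der}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\bC}{\mathbf C}
\newcommand{\git}{/\!\!/}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Nonvanishing of structure constants]{Nonvanishing of structure constants in the centers of group algebras of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group of rank $n$ over $\F_q$ with simply connected derived group. We exclude characteristic $2$ in types $B,C,F$ and characteristic $3$ in type $G$. We show that a structure constant of the center of $\Z[G(\F_q)]$ at semisimple classes is nonzero as soon as it is nonzero over one extension of $\F_q$ whose degree has no prime factor $\le n+1$. The same holds for any number of factors and for closures of arbitrary conjugacy classes. Thus these problems have no exceptions over small fields. The proof shows that every component of the relevant character variety which is defined over $\F_q$ has a rational point. It rests on a curious hard Lefschetz theorem in positive characteristic which needs no genericity assumption on the classes.
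\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The structure constants of the center of a group algebra count the factorizations of an element into members of prescribed conjugacy classes. Farahat and Higman \cite{FH59} described how these numbers depend on $n$ for the symmetric groups $S_n$. For $GL_n(q)$, Wan and Wang \cite{WW18} proved that the constants of top degree for the reflection length do not depend on $n$. Polynomiality in $q^n$ was studied by M\'eliot \cite{M14} and proved for the classical groups by Kannan and Ryba \cite{KR21}.

Wan and Wang also asked about the dependence on $q$. They proposed that the structure constants are values of generic polynomials with nonnegative coefficients in $q-1$ \cite[Conjecture 5.3 and \S5.2(6)]{WW18}. Such a polynomial, if nonzero, vanishes at no prime power. So positivity would imply that what occurs in a product of classes over large fields already occurs over the smallest field where the question makes sense. We do not study positivity here. Our goal is to prove this nonvanishing principle for semisimple classes and for class closures, in all Lie types and with no stable range.

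\subsection{}
Macbeath \cite{Ma69} determined the products of semisimple classes in $SL_2(q)$. Gow \cite{Go00} proved that the product of two regular semisimple classes of a finite simple group of Lie type contains every nontrivial semisimple element; see \cite{GT24} for extensions. For general classes the usual tools are the Lang--Weil estimate and character bounds such as \cite{BLST18}, and these require $q$ to be large compared with the rank. Exact counts are available for generic tuples of classes in $GL_n$ \cite{HLRV11, Le13}, and for generic tuples of split regular semisimple classes in reductive groups \cite{GKNW24}.

\subsection{}
Let $G$ be a connected reductive group of rank $n$ over $\F_q$, not necessarily split, and let $p$ be the characteristic. We make the following assumption.
\begin{itemize}
\item[(H)] The derived group $G_\der$ is simply connected, $p\neq2$ if the Dynkin diagram has a double edge, and $p\ne3$ if it has a triple edge.
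\end{itemize}
There is thus no condition on $q$ in types $A$, $D$, $E$, twisted or not. Let $\bC=(C_0,\dots,C_r)$ be geometric conjugacy classes of $G$, where $r\ge1$, and set
\[
X_\bC=\{(g_0,\dots,g_r)\in \overline C_0\times\dots\times\overline C_r \mid g_0g_1\cdots g_r=1\}.
\]

\begin{thm}[see \S\ref{ss:descent}]\label{thm:main}
Assume {\rm(H)}, and let the $C_i$ be defined over $\F_q$. The following are equivalent.
\begin{enumerate}
\item $X_\bC(\F_q)\neq\emptyset$.
\item $X_\bC$ contains a geometrically irreducible subvariety defined over $\F_q$.
\item $X_\bC(\F_{q^a})\neq\emptyset$ for some $a$ with no prime factor $\le n+1$.
\end{enumerate}
\end{thm}

A semisimple class $C$ is closed, and under (H) the set $C(\F_q)$ is a single conjugacy class of $G(\F_q)$. Let $K_C$ be its class sum, and let $a_{C_1C_2}^{C_3}(q)$ be the coefficient of $K_{C_3}$ in $K_{C_1}K_{C_2}$.

\begin{cor}\label{cor:main}
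Assume {\rm(H)}, and let $C_1,C_2,C_3$ be semisimple classes defined over $\F_q$. If $a_{C_1C_2}^{C_3}(q)=0$, then $a_{C_1C_2}^{C_3}(q^a)=0$ for every $a$ prime to $(n+1)!$. In particular, if a nonzero polynomial $P$ satisfies $a_{C_1C_2}^{C_3}(q^a)=P(q^a)$ for all $a\equiv1$ modulo some positive integer, then $P(q)>0$.
\end{cor}

The closures cannot be removed from Theorem~\ref{thm:main}, and some condition on $a$ is necessary; see \S\ref{ss:examples}. The theorem does not say when the equation is solvable over large fields. That is a form of the Deligne--Simpson problem, which was solved for class closures in $GL_n(\mathbb C)$ in \cite{CB04}. It says that the answer for large fields is the answer for all fields.

\subsection{}
We deduce Theorem~\ref{thm:main} from a result on character varieties. A tuple in $G$ is \emph{irreducible} if it lies in no proper parabolic subgroup. The irreducible tuples in $C_0\times\dots\times C_r$ with product $1$ have a locally closed image $M^\irr_\bC$ in $G^{r+1}\git G$.

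\begin{thm}[Theorem~\ref{thm:component}]\label{thm:intro2}
Assume {\rm(H)}. Let $Z$ be the closure of a connected component of $M_\bC^\irr$, and suppose that $Z$ is defined over $\F_q$. Then $Z$ is geometrically irreducible, and its Frobenius eigenvalues on $IH_c^*(Z)$ are roots of unity times powers $q^j$. The multiset of exponents is invariant under $j\mapsto\dim Z-j$. Consequently $Z(\F_q)\ne\emptyset$. If $Z\subset M^\irr_\bC$, then $|Z(\F_q)|\equiv1\pmod q$.
\end{thm}

It matters that the symmetry holds for each component separately. A symmetry of the total count would give at best the number of rational components modulo $q$, and that might be zero.

\subsection{}
The symmetry in Theorem~\ref{thm:intro2} is the curious Poincar\'e duality of Hausel and Rodriguez-Villegas \cite{HRV08}, who conjectured that it comes from a Lefschetz operator $\omega$. Mellit \cite{Me19} proved this for generic complex character varieties of $GL_n$, and Su \cite{Su26} treated generic complex character varieties of reductive groups. A version for the intersection cohomology of singular complex character varieties is predicted in \cite{dCM20}. From \cite{Me19} we take the use of Deodhar cells \cite{Deo85}, the idea of checking the Lefschetz property on each cell, and the use of Springer theory. Our treatment of $\omega$ in a family over a torus was influenced by \cite{GHM21}.

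Three further steps are needed here. First, for nongeneric classes there are cells with the wrong symmetry. We show that they cancel against the unstable strata for a stability condition (Theorem~\ref{thm:stable}). Second, in bad characteristic the stable locus can be singular, and we show that it is still rationally smooth (Proposition~\ref{prop:pure}). Third, we show that $\omega$ respects the decomposition theorem, which separates the components (Lemma~\ref{lem:commute}). No character theory or case analysis is used.

\subsection{}
Section~\ref{sec:flags} introduces tuples with flags and their instability strata. Section~\ref{sec:cells} constructs $\omega$ and computes it on cells. Section~\ref{sec:stable} studies the stable locus. The two theorems above are proved in Section~\ref{sec:points}. Section~\ref{sec:disc} contains examples, an application and open questions.

\section{Tuples with flags}\label{sec:flags}

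In this section we fix conventions, prove a lemma in linear algebra, and describe the instability strata of the space of tuples with flags. Assumption (H) is not needed until \S\ref{ss:pure}.

\subsection{Conventions}\label{ss:conv}
We work over $k=\overline\F_p$, with coefficients $\La=\overline\Q_\ell$ for a prime $\ell\ne p$. Each object is defined over some finite field $\F_Q$, which may be enlarged unless it has been specified. Functors are derived. We use weights and perverse sheaves as in \cite{BBD82}, and sheaves on stacks as in \cite{LO08}. If $\kappa$ is the map from a separated stack with finite inertia to its coarse space, then $\kappa_!\La=\kappa_*\La=\La$ \cite{Ol15}.

Let $B=TU$ be a Borel subgroup of $G$, let $W$ be the Weyl group, and put $N=\dim U$. We fix a positive definite $W$-invariant rational form $(\,,)$ on $X_*(T)$, and use it to identify rational characters and cocharacters.

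Call a positive integer \emph{small} if its prime factors are at most $n+1$. Every finite subgroup of $GL_n(\Z)$ has small order. Consider a torsor, defined over $\F_Q$, under a finite diagonalizable group of small order. Frobenius permutes its points by an affine map whose linear part is the $Q$th power. This permutation therefore has small order.

\subsection{Lefschetz modules}
Let $A$ be a polynomial ring over $\La$ on finitely many generators of degree $1$, and let $\mathfrak m$ be the ideal they generate. Give $\omega$ degree $2$. A graded $A[\omega]$-module $V$ is \emph{Lefschetz over $A$ with center $d$} if it is free of finite rank over $A$ and
\[
\omega^i\colon (V/\mathfrak mV)_{d-i}\longrightarrow (V/\mathfrak mV)_{d+i}
\]
is bijective for all $i\ge0$. We omit ``over $A$'' when $A=\La$. Our gradings will always come from Frobenius: $V_j$ is the sum of the generalized eigenspaces for the eigenvalues $\zeta Q^j$ with $\zeta$ a root of unity. Cohomological degrees are ignored.

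\begin{lem}\label{lem:lef}
For fixed $A$ and $d$, the Lefschetz modules are closed under kernels, cokernels and extensions. Hence if two terms of an exact triangle $V'\to V\to V''\to V'$ are Lefschetz, so is the third.
\end{lem}

\begin{proof}
Extensions and the case $A=\La$ follow from the five lemma. Next, for $A=\La$, there is no nonzero map from a module with center $d$ to one with center $d'>d$. Indeed, the source is generated by elements of degree $d-i$ killed by $\omega^{i+1}$, for $i\ge0$, while $\omega^{i+1}$ is injective in degree $d-i$ of the target.

Now let $\phi\colon V\to V'$ be a map of Lefschetz modules over $A$, with reduction $\bar\phi$ modulo $\mathfrak m$. Filter the complex $V\to V'$ by powers of $\mathfrak m$. This filtration is finite in each degree. The $j$th piece of the first page of its spectral sequence is $(\ker\bar\phi\oplus\operatorname{coker}\bar\phi)\otimes A_j$, which is Lefschetz with center $d+j$. The differentials commute with $\omega$ and raise $j$, so they vanish. Hence $\operatorname{gr}\ker\phi=\ker\bar\phi\otimes A$ and $\operatorname{gr}\operatorname{coker}\phi=\operatorname{coker}\bar\phi\otimes A$. The lemma follows.
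\end{proof}

\subsection{Semistability}
Let $\tG$ be the variety of pairs $(g,B')$ with $B'$ a Borel subgroup and $g\in B'$. The canonical map $B'\to T$ defines a map $\tG\to T$, with fibers $\tG_t=G\times^BtU$. Fix $t_1,\dots,t_r\in T$, and consider
\[
\mathsf m\colon \mathcal Y=\tG\times\tG_{t_1}\times\dots\times\tG_{t_r}\to G,\qquad (g_i,B_i)_{0\le i\le r}\mapsto g_0\cdots g_r.
\]
Put $\tX=\mathsf m^{-1}(1)$ and $\fX=[\tX/G]$. We write $\nu$ for the map to $T$ given by the first factor, and a subscript $t$ for a fiber of $\nu$. The flag $B_0$ defines a map $\fX\to BT$. Set
\[
D=D_G=(r-1)N-n.
\]
Counting equations shows that all components of $\fX_t$ have dimension at least $2D$, and all components of $\fX$ have dimension at least $2D+n$.

Let $\fb_i$ and $\fn_i$ be the Lie algebras of $B_i$ and its unipotent radical. After right translation, the tangent space of a fiber of $\tG\to T$ at $(g_i,B_i)$ maps onto $(1-\Ad g_i)\fg+\fn_i$. Applying this for $i=0,1,\dots,r$ in turn, we obtain for $\eta\in\fg^*$:
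\begin{equation}\label{eq:mult}
\eta\circ d\mathsf m \text{ kills }\ker d\nu
\iff g_i\eta=\eta\text{ and }\eta(\fn_i)=0\text{ for all }i.
\end{equation}
This holds at points of $\tX$ with values in any $k$-algebra.

Fix strictly dominant characters $\theta_0,\dots,\theta_r$. For a cocharacter $\mu$ of $G$, let $P_\mu$ be the parabolic subgroup of those $g$ for which $\lim_{z\to0}\mu(z)g\mu(z)^{-1}$ exists. Some $P_\mu$-conjugate of $\mu$ lies in $B_i$, and its image $\mu_{B_i}\in X_*(T)$ is well defined. We call $\mu$ \emph{admissible} for $x=(g_i,B_i)\in\tX$ if all $g_i$ lie in $P_\mu$, and we put
\[
\deg_x\mu=\sum_{i=0}^r\langle\theta_i,\mu_{B_i}\rangle .
\]
The point $x$ is \emph{semistable} if $\deg_x\mu\le0$ for all admissible cocharacters of $G_\der$. This is the Hilbert--Mumford criterion for the ample line bundle defined by the $\theta_i$.

Suppose that $G$ is semisimple. We call $\theta$ \emph{generic} if $\sum_i\langle\theta_i,w_i\varpi\rangle\ne0$ for all $w_i\in W$ and all fundamental coweights $\varpi$. Such $\theta$ exist. A cocharacter $\mu\neq0$ is a positive combination of the fundamental cocharacters of the maximal parabolic subgroups containing $P_\mu$, and the degree is additive on these. So for generic $\theta$ and semistable $x$ we have $\deg_x\mu<0$ for all admissible $\mu\neq0$. Thus semistable points are stable, and $\fX^\sst$ is separated with finite inertia.

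\begin{lem}\label{lem:kempf}
Let $x\in\tX$, and let $0\ne\eta\in\fg^*$ be fixed by all $g_i$ and vanish on all $\fb_i$. Then there is an admissible $\mu$ with $\deg_x\mu>0$. If $\eta$ is an eigenvector of negative weight for a cocharacter $\lambda$, we may choose $\mu$ commuting with $\lambda$ and with $(\lambda,\mu)<0$.
\end{lem}

\begin{proof}
The weights of $\eta$ for a maximal torus of $B_i$ are roots of $B_i$, so $\eta$ is unstable. Let $\mu$ be its optimal cocharacter \cite{Ke78}. Then $P_\mu$ contains the stabilizer of the line $k\eta$, so $\mu$ is admissible. Moreover, for every maximal torus $T'\subset P_\mu$, the $P_\mu$-conjugate of $\mu$ in $T'$ is a positive multiple of a convex combination of the $T'$-weights of $\eta$. Taking $T'\subset P_\mu\cap B_i$ gives $\langle\theta_i,\mu_{B_i}\rangle>0$. Taking $T'$ to contain the image of $\lambda$ gives the last assertion.
\end{proof}

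\subsection{The unstable strata}
For a reductive subgroup $L\supset T$, we write $\tX_L$ and $\fX_L$ for any of the analogous spaces formed with $W$-conjugates of the $t_i$ and the $\theta_i$.

\begin{prop}\label{prop:HN}
The complement of $\fX^\sst$ in $\fX$ has a finite stratification with the following property. Each stratum receives a universal homeomorphism from a stack $[X^+/P]$, where $P$ is a proper parabolic subgroup with Levi subgroup $L\supset T$. There is a smooth $P$-equivariant map $X^+\to\tX_L^\sst$, compatible with $\nu$, whose fibers are affine spaces of dimension $r(N-N_L)$.
\end{prop}

\begin{proof}
We use the instability stratification \cite{Ke78, He78, Ki84, RR84}; see also \cite{HL14}. It has the following form in any characteristic. A stratum is given by a noncentral rational cocharacter $\lambda$ and a component of the variety of $\lambda$-fixed $(r+1)$-tuples of flags. Let $P=P_\lambda$ and $L=Z_G(\lambda)$. Replacing $B_i$ by $B_i\cap L$ identifies the $\lambda$-fixed points of $\tX$ over this component with a variety $\tX_L$. Every $x\in\tX_L^\sst$ satisfies
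\begin{equation}\label{eq:RR}
\deg_x\mu\le(\lambda,\mu)\quad\text{for all admissible cocharacters $\mu$ of $L$}.
\end{equation}
If $X^+$ consists of the points of $\tX$ whose limit under $\lambda$ lies in $\tX_L^\sst$, then $G\times^PX^+$ maps to the stratum by a finite bijection. After conjugation we may assume that $T\subset L$ and that $B_0$ is $L$-conjugate to $B$ on $\tX_L$. Then the maps $\nu$ and the maps to $BT$ agree.

It remains to describe the fibers. Let $U_P$ be the unipotent radical of $P$, with Lie algebra $\fu$. The attracting set in $\mathcal Y$ of a point $x\in\tX_L^\sst$ is an affine space of dimension $(r+1)\dim\fu$, and $\mathsf m$ maps it equivariantly to $U_P$. As in \eqref{eq:mult}, a covector $\eta\in\fu^*$ killing the differential of this map at $x$ is fixed by all $g_i$ and vanishes on all $\fu\cap\fb_i$. We may take $\eta$ to be an eigenvector for $\lambda$, necessarily of negative weight. Extended by zero on the other weight spaces of $\fg$, it vanishes on all $\fb_i$. Lemma~\ref{lem:kempf} and \eqref{eq:RR} force $\eta=0$.

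So this map is smooth at $x$, and by contraction it is smooth everywhere. Therefore $X^+\to\tX_L^\sst$ is smooth of relative dimension $r\dim\fu$. Its fibers are smooth and are contracted to a point by $\lambda$, so they are affine spaces.
\end{proof}

\section{Cells and the Lefschetz class}\label{sec:cells}

In this section we define the class $\omega$ near each fiber of $\nu$, decompose $\fX$ into cells, and compute the cohomology of the cells.

\subsection{The class $\omega$}
The form $(\,,)$ defines a class $c\in H^4(BG,\La(2))$. After scaling, we lift it to $\Z_\ell(2)$-coefficients. If a discrete group $\Gamma$ acts by automorphisms of a $G$-torsor over a stack $\fY$, we get a map $B\Gamma\times\fY\to BG$. The slant product of the pullback of $c$ with a class in $H_2(\Gamma)$ lies in $H^2(\fY)(2)$. This is the \'etale version of the usual construction of the symplectic form on a character variety.

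Let $t\in T(k)$, and let $T_{(t)}$ be the strict henselization of $T$ at $t$. Since $k=\overline\F_p$, there is an integer $e>0$ with $g^e=1$ for all $g$ in $tU$ and in the cosets $t_iU$. We choose it so that this also holds for the $W$-conjugates of the $t_i$. The $\ell$th power map is an automorphism of the scheme $B\times_TT_{(1)}$. Indeed, it is an automorphism of $T_{(1)}$, and it acts on each root quotient of $U$ by a scalar congruent to $\ell$. Hence over $\fX\times_TT_{(t)}$ the element $g_0^e$ has a canonical $\ell^j$th root in $B_0$. So the group
\[
\Gamma_j=\big\langle\gamma_0,\dots,\gamma_r,\delta\ \big|\ \gamma_0\cdots\gamma_r,\ \ \gamma_0^e\delta^{-\ell^j},\ \ \gamma_1^e,\dots,\gamma_r^e\big\rangle
\]
acts on the tautological $G$-torsor, with $\gamma_i$ acting by $g_i$. The first relator taken $e$ times, minus the sum of the other relators, is a $2$-cycle modulo $\ell^j$. These cycles are compatible as $j$ varies. They give a Frobenius invariant class
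\[
\omega\in H^2\big(\fX\times_TT_{(t)},\La(2)\big).
\]
We shall use two properties which follow from the construction.
\begin{itemize}
\item[(W1)] On $\fX_t$ we have $\delta=1$, so $\omega$ is pulled back from the stack of tuples $(g_i)$ without flags.
\item[(W2)] On a stack $[X^+/P]$ of Proposition~\ref{prop:HN}, $\omega$ is the pullback of the corresponding class for $L$. This holds because $H^*(BP)=H^*(BL)$, and the canonical roots lie in $B_0\cap P$ and project to those in $B_0\cap L$.
\end{itemize}

\subsection{The cells}
Fixing $B_0=B$, we have $\fX=[Y/B]$, where $Y$ consists of the $(g_i,B_i)_{i\ge1}$ in $\prod_i\tG_{t_i}$ with $g_1\cdots g_r\in B$. For a unit $z$, let $[z]$ denote its Kummer class in $H^1$.

\begin{prop}\label{prop:cells}
The variety $Y$ has a finite $B$-stable stratification by cells of the form $\Gm^m\times\A^{rN-m/2}$. For each cell, with coordinates $z_1,\dots,z_m$ on $\Gm^m$, there are roots $\beta_1,\dots,\beta_m$ such that:
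\begin{enumerate}
\item $\nu$ is a constant times $\prod_j\beta_j^\vee(z_j)^{-1}$;
\item the $z_j$ are $B$-eigenfunctions, and their weights have the same rational span as the $\beta_j$;
\item on each component of a fiber of $\nu$, the class $\omega$ is a nonzero scalar times $\sum_{i<j}(\beta_i^\vee,\beta_j^\vee)[z_i][z_j]$.
\end{enumerate}
The cells are defined over any field over which $G$ is split and the $t_i$ are rational.
\end{prop}

\begin{proof}
First fix the relative position $w_i$ of $B$ and $B_i$ for each $i$. Writing $w=w_i$, we have $B_i=u\dot wB\dot w^{-1}u^{-1}$ and
\begin{equation}\label{eq:word}
g_i=u\dot w\,(t_iu'u'')\,\dot w^{-1}u^{-1}=(u\dot w)\cdot t_i\cdot(u'\dot w^{-1})\cdot(\dot wu''\dot w^{-1}u^{-1})
\end{equation}
for unique $u\in U\cap{}^wU^-$, $u'\in U\cap{}^{w^{-1}}U^-$ and $u''\in U\cap{}^{w^{-1}}U$. Choose a reduced word for $w$. Up to constants in $T$, the first and third factors are each products of $l(w)$ \emph{letters} $x_\alpha(y)\dot s_\alpha$, with $\alpha$ simple and $y$ a free coordinate. Thus $g_1\cdots g_r$ is a word in $2\sum_il(w_i)$ letters, constants in $T$, and elements of $U$ which depend only on the $u''$ and on earlier letters.

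We read this word from the left. Suppose that the part already read equals $u_1\tau\dot vu_2$, where $v\in W$ is constant and $u_1,u_2\in U$ and $\tau\in T$ are regular functions. For the next letter we have $u_2x_\alpha(y)\dot s_\alpha\in x_\alpha(z)\dot s_\alpha U$, where $z-y$ depends only on earlier coordinates. We replace the coordinate $y$ by $z$, and distinguish three cases.
\begin{enumerate}
\item[(i)] If $v\alpha>0$, then $z\in\A^1$ is arbitrary and $v$ becomes $vs_\alpha$.
\item[(ii)] If $v\alpha<0$ and $z=0$, then $v$ becomes $vs_\alpha$.
\item[(iii)] If $v\alpha<0$ and $z\neq0$, we use the identity
\begin{equation}\label{eq:sl2}
x_\alpha(z)\dot s_\alpha=x_{-\alpha}(z^{-1})\,\alpha^\vee(z)\,x_\alpha(-z^{-1}).
\end{equation}
Then $v$ is unchanged and $\tau$ is multiplied by $(v\alpha)^\vee(z)$.
\end{enumerate}
The product lies in $B$ exactly when $v=1$ at the end. A cell is given by the $w_i$ and a sequence of cases ending with $v=1$. Let $z_j$ and $\beta_j=v\alpha$ be the coordinate and the root at the $j$th of its $m$ steps of type (iii). Types (i) and (ii) occur equally often, so the number of affine coordinates is
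\[
\sum_i(N-l(w_i))+\Big(\sum_il(w_i)-\frac m2\Big)=rN-\frac m2.
\]
Statement (1) is now clear.

The successive $v$ are the positions, relative to $B$, of the flags in the galleries of the chosen types which join the translates by $g_1\cdots g_{i-1}$ of $B$, $B_i$ and $g_iBg_i^{-1}$. So the cells are $B$-stable. The $z_j$ are units, hence eigenfunctions of the connected group $B$. If $\sigma$ is the product of all reflections read before a letter $x_\alpha(y)\dot s_\alpha$, then $T$ acts on its coordinates $y$ and $z$ by $\sigma\alpha$. By induction, $\sigma=s_{\beta_1}\cdots s_{\beta_{j-1}}v$ at the $j$th step of type (iii). So $z_j$ has weight $s_{\beta_1}\cdots s_{\beta_{j-1}}\beta_j$, which proves (2).

For (3) we compute in a central extension, in the manner of Steinberg and Matsumoto \cite{Mat69}. For a finitely generated $k$-algebra $R$, put $\mathcal A_R=H^2(\Spec R,\La(2))$. The slant product $H_2(G(R),\Z)\to\mathcal A_R$ determines a central extension of $G(R)$ by the $\Q$-vector space $\mathcal A_R$. Restrict it to the subgroup $G(R)^+$ generated by the elements of finite order. This extension has no automorphisms, so it is functorial in $R$. It has the following properties.
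\begin{enumerate}
\item[(a)] Locally finite subgroups, such as $G(k)$, $T(k)U(R)$ and $U^-(R)$, lift uniquely. These lifts $g\mapsto\tilde g$ are compatible with conjugation.
\item[(b)] Since $\mathcal A_{k[z^{\pm1}]}=0$, each unit $z\in R$ determines a lift of the homomorphism $G(k[z^{\pm1}])^+\to G(R)^+$. In particular it determines lifts $h_\beta(z)$ of $\beta^\vee(z)$. The identity \eqref{eq:sl2} holds for the lifts, and $h_\beta(z^{-1})=h_\beta(z)^{-1}$.
\item[(c)] The commutator of $h_\beta(z)$ and $h_\gamma(z')$ is a fixed nonzero scalar times $(\beta^\vee,\gamma^\vee)[z][z']$. Indeed, the corresponding $T$-torsor on $B\Z^2\times\Spec R$ has Chern class $\beta^\vee e_1[z]+\gamma^\vee e_2[z']$, where $e_1,e_2$ is the basis of $H^1(\Z^2)$, and $c$ restricts to the quadratic form on $BT$.
\end{enumerate}
Let $R$ be the ring of a reduced component of a fiber of $\nu$ on the cell. By Hopf's formula, $\omega$ is $\pm e$ times the central element $\tilde g_0\cdots\tilde g_r$. By (a), $\tilde g_i$ is the product of the lifts of the factors in \eqref{eq:word}. By (a) and (b), the computation above is valid for the lifts.

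Rescale the $z_j$ by constants so that they are characters of the torus factor of $\Spec R$. Then $\prod_j\beta_j^\vee(z_j)=1$, and the factors in the lift of $T(k)U(R)$ cancel. We obtain
\[
\tilde g_0\cdots\tilde g_r=h_{\beta_1}(z_1)\cdots h_{\beta_m}(z_m)=:\vartheta .
\]
Inversion on the torus acts trivially on $\mathcal A_R$ and inverts each $h_{\beta_j}(z_j)$. Hence $\vartheta^{-1}=h_{\beta_m}(z_m)\cdots h_{\beta_1}(z_1)$. So $\vartheta^2$ is the product of the commutators of all pairs $i<j$, and (3) follows from (c).
\end{proof}

\subsection{Cohomology of a cell}
Let $\fC\subset\fX$ be the quotient of a cell by $B$. We call $\Pi=\nu(\fC)$ its \emph{wall}. It is a coset of the subtorus $T_\Pi$ generated by the $\beta_j^\vee$. Let $A_\Pi\subset H^*(BT,\La)$ be the polynomial ring generated by the characters of $T/T_\Pi$.

\begin{lem}\label{lem:cell}
The complex $\nu_!\La_\fC$ has lisse cohomology sheaves on $\Pi$. For $t\in\Pi$, the graded dual of $H_c^*(\fC_t)$ is Lefschetz over $A_\Pi$ with center $-D$.
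\end{lem}

\begin{proof}
Up to shift and twist, $\nu_!\La_\fC$ is the direct image from $[\Gm^m/T]$. It is therefore equivariant for the transitive action of $\Gm^m$ on $\Pi$, which gives the first statement.

Let $h=\dim\Pi$. A reduced component of the fiber of $\Gm^m\to\Pi$ is a torus of dimension $m-h$. By Proposition~\ref{prop:cells}(2), $T$ acts on it by translations, with orbits of dimension $h$. The identity component $S$ of the kernel maps isogenously to $T/T_\Pi$. Let $\bar T$ be the quotient torus, of dimension $m-2h$. The corresponding component of $\fC_t$ has cohomology $H^*(\bar T)\otimes A_\Pi$. By its weight, $\omega$ lies in $H^2(\bar T)=\bigwedge^2H^1(\bar T)$.

We claim that this $2$-form is nondegenerate. Define $\partial\colon\Q^m\to X_*(T)_\Q$ by $\partial x=\sum_jx_j\beta_j^\vee$, and put
\[
\mathsf e(x,y)=\sum_{i<j}(\beta_i^\vee,\beta_j^\vee)x_iy_j+\frac12\sum_j(\beta_j^\vee,\beta_j^\vee)x_jy_j.
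\]
The form $\mathsf e$ is triangular, hence nondegenerate, and $\mathsf e(x,y)+\mathsf e(y,x)=(\partial x,\partial y)$. So by Proposition~\ref{prop:cells}(3), $\omega$ is a nonzero multiple of the restriction of $\mathsf e$ to $\ker\partial$. This subspace has codimension $h$, so the radical of the restriction has dimension at most $h$. The radical contains the $h$ orbit directions, and the claim follows.

Thus $H^*(\bar T)$ is Lefschetz with center $m/2-h$. The reduced stack $\fC_t$ is smooth of dimension
\[
(m-h)+(rN-m/2)-(N+n)=D+(m/2-h).
\]
Poincar\'e duality finishes the proof.
\end{proof}

\section{The stable locus}\label{sec:stable}

In this section $G$ is semisimple and $\theta$ is generic. We show that the cohomology of $\fX_t^\sst$ does not depend on $t$ and is Lefschetz. We then show that $\fX_t^\sst$ is rationally smooth under assumption (H).

\subsection{Independence of the eigenvalues}

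\begin{thm}\label{thm:stable}
The complex $\nu_!\La_{\fX^\sst}$ has lisse cohomology sheaves on $T$. For every $t_0\in T$ the following hold.
\begin{enumerate}
\item $H_c^*(\fX_{t_0}^\sst)$ is Lefschetz with center $D$.
\item Every component of $\fX_{t_0}^\sst$ has dimension $2D$.
\item If $G$ is split over $\F_Q$ and $t_0,\dots,t_r\in T(\F_Q)$, then the Frobenius eigenvalues on $H_c^*(\fX_{t_0}^\sst)$ are of the form $\zeta Q^j$ with $\zeta$ of small order.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the finite set consisting of $T$ and the walls of the cells of all the stacks $\fX_L$, for Levi subgroups $L\supset T$ including $G$. For each $\Pi$ in this set we define a point $t\in\Pi$ and a triangulated functor $\Phi_\Pi$ on complexes on $T$.

If $\Pi\neq T$, choose $t\in\Pi$ lying only on walls that contain $\Pi$. Choose a function $f$ near $t$ which vanishes on $\Pi$ and is smooth at $t$ on each larger wall. Let $\Phi_\Pi$ be the stalk at $t$ of the vanishing cycles of $f$. If $\Pi=T$, take $t=t_0$, and let $\Phi_T$ be the stalk at a geometric generic point of $T_{(t_0)}$. In both cases $\Phi_\Pi$ depends only on the restriction to $T_{(t)}$, and a chosen lift of Frobenius acts on it.

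Suppose that $\mathcal G$ is supported on a wall $\Pi'$ and has lisse cohomology there. Then
\begin{equation}\label{eq:Phi}
\Phi_\Pi\mathcal G=0\ \text{ if }\Pi'\ne\Pi,\qquad \Phi_\Pi\mathcal G=\mathcal G_t\ \text{ up to a fixed shift if }\Pi'=\Pi.
\end{equation}

For a locally closed substack $\fY$ of $\fX_L$, let $V(\fY)$ be the graded dual of the cohomology of $\Phi_\Pi(\nu_!\La_\fY)$. It is an $A_\Pi[\omega]$-module, and a decomposition of $\fY$ into an open and a closed part gives an exact triangle of such modules. By \eqref{eq:Phi} and Lemmas~\ref{lem:cell} and~\ref{lem:lef}, $V(\fX_L)$ is Lefschetz over $A_\Pi$ with center $-D_L$.

We claim that the same holds for $V(\fX_L^\sst)$, and argue by induction on $\dim L$. We give the step for $L=G$. By Proposition~\ref{prop:HN} and (W2), the module of an unstable stratum is some $V(\fX_L^\sst)$ with $L\neq G$, with its degrees lowered by
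\[
r(N-N_L)-(N-N_L)=D_G-D_L.
\]
So it is Lefschetz over $A_\Pi$ with center $-D_G$. The claim follows from Lemma~\ref{lem:lef}.

Put $\mathcal F=\nu_!\La_{\fX^\sst}$. This complex is bounded, since $\fX^\sst$ has finite stabilizers. Thus $V(\fX^\sst)$ is both finite dimensional and free over $A_\Pi$. If $\Pi\ne T$, then $A_\Pi$ is infinite dimensional, and we conclude that $\Phi_\Pi\mathcal F=0$.

The same induction shows that each simple perverse constituent of $\mathcal F$ is a shifted lisse sheaf on a wall. By \eqref{eq:Phi}, $\Phi_\Pi$ sends all these constituents to a single cohomological degree, and is nonzero on those supported exactly on $\Pi$. So no constituent is supported on a wall other than $T$, and $\mathcal F$ has lisse cohomology. The specialization map $\mathcal F_{t_0}\to\Phi_T\mathcal F$ is therefore an isomorphism. It commutes with $\omega$ and Frobenius, so the case $\Pi=T$ of the claim gives (1).

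The cohomology $H_c^*(\fX_{t_0}^\sst)$ is that of a variety, so it has no negative weights. By (1) it vanishes in degrees $j>2D$. This gives the upper bound in (2), and the lower bound was noted in Section~\ref{sec:flags}.

Walls of proper Levi subgroups are different from $T$. So the eigenvalues in (3) occur in the $H_c^*(\fC_{t_0})$, for cells $\fC$ of $\fX$ with wall $T$. The components of $\fC_{t_0}$ form a torsor under a finite diagonalizable group whose order divides that of $X_*(T)/\sum_j\Z\beta_j^\vee$. The subgroup $W'$ generated by the $s_{\beta_j}$ acts trivially on this quotient and has no nonzero invariants in $X_*(T)$. Hence $|W'|$ kills the quotient, whose order is therefore small. By \S\ref{ss:conv}, a small power of Frobenius fixes all the components. Their cohomology is that of split tori, up to a Tate twist, and (3) follows.
\end{proof}

\subsection{Rational smoothness}\label{ss:pure}
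Call a variety \emph{pure} if its constant sheaf is pure of weight $0$. By \cite[5.3.8 and 5.4.5]{BBD82}, the connected components of a pure variety are irreducible, and the constant sheaf on each is its intersection complex. Purity is local for the smooth topology and is preserved by universal homeomorphisms. Part (1) of the next lemma is a form of the Cayley trick.

\begin{lem}\label{lem:cayley}
Let $S$ be a smooth connected variety.
\begin{enumerate}
\item Let $S_0$ be the common zero set of functions $f_1,\dots,f_s$ on $S$. If $I=\{\sum_i\xi_if_i=0\}\subset S\times\PP^{s-1}$ is pure, then so is $S_0$.
\item If $f\neq0$ and $\{f=0\}\subset S$ is pure, then $\{f+uv=0\}\subset S\times\A^2$ is pure.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho\colon I\to S$ be the projection. The powers of the hyperplane class give a distinguished triangle
\[
\bigoplus_{j=0}^{s-2}\La_S[-2j](-j)\to\rho_*\La_I\to\La_{S_0}[2-2s](1-s)\to .
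\]
In (1) the first two terms are pure, so the third has weights $\ge0$. It also has weights $\le0$, which proves (1).

The variety in (2) is a chart of the variety $I$ for the two functions $f,u$ on $S\times\A^1$. Let $d=\dim I$. The triangle shows that $\rho_*\La_I[d]$ is perverse and pure. The sheaf $\La_I[d]$ is perverse, because $I$ is a hypersurface. Let $\mathcal K$ be its part of weight $<d$, and let $\mathcal P$ be the pure quotient. The singular locus of $I$ lies in $\{\xi_2=0\}$, where $\rho$ is a closed immersion, so $\rho_*\mathcal K$ is perverse. It follows that $\pH^1(\rho_*\mathcal P)=0$, and then $\pH^{-1}(\rho_*\mathcal P)=0$ by relative hard Lefschetz. So $\rho_*\mathcal K$ embeds in a perverse sheaf which is pure of weight $d$. Hence $\mathcal K=0$.
\end{proof}

\begin{prop}\label{prop:pure}
Assume {\rm(H)}. For every smooth variety $S$ with a map $\sigma\colon S\to T$, the fiber product $\tX^\sst\times_TS$ is pure. In particular $\tX_{t_0}^\sst$ is pure.
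\end{prop}

\begin{proof}
Let $\fg_\ad$ be the Lie algebra of the adjoint group. Under (H), the invariant form on the Chevalley lattice, normalized so that long roots have square length $2$, gives an equivariant isomorphism $\fg^*\cong\fg_\ad$. It identifies $\fn_i^\perp$ with the Borel subalgebra $\fb_{i,\ad}$, and $\fb_i^\perp$ with its nilradical.

Let $x\in\tX^\sst$, and let $\eta$ satisfy the conditions in \eqref{eq:mult}. These say that $\eta$ is in the Lie algebra of the stabilizer of $x$ in $G_\ad$. Its nilpotent part is fixed by all $g_i$ and lies in all $\fb_i^\perp$, so it is zero by Lemma~\ref{lem:kempf}. Thus $\eta$ is semisimple. If $\eta\circ d\mathsf m=0$, then also $\eta\in\fb_0^\perp$, and so $\eta=0$. Hence $\mathsf m$ is smooth at $x$, and $\tX^\sst$ is smooth.

We now use induction on $\dim G$. View $T=\Gm^n$ as an open subset of $\A^n$. By Lemma~\ref{lem:cayley}(1), it suffices to prove the purity of the hypersurface
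\[
I=\{\psi=0\}\subset\tX^\sst\times S\times\PP^{n-1},\qquad\psi(x,y,\xi)=\langle\xi,\nu(x)-\sigma(y)\rangle .
\]
Let $(x,y,\xi)$ be a singular point of $I$. Then $x$ is a critical point of $\langle\xi,\nu\rangle$ on $\tX$. So $\xi\circ d\nu=\eta\circ d\mathsf m$ on $T_x\mathcal Y$ for some $\eta\ne0$, and $\eta$ is semisimple by the previous paragraph. The restricted Lie algebra generated by $\eta$ belongs to a subgroup scheme $\Delta\cong(\mu_p)^j$ of $G_\ad$ which fixes $x$. In any $\Delta$-module, $\eta$ acts invertibly on the sum of the nontrivial weight spaces. We call this sum the \emph{moving part}.

\smallskip
\noindent\emph{Step 1: the fixed locus.}
Let $H=Z_G(\Delta)^\circ$, a proper reductive subgroup of maximal rank. Each $Z_{B_i}(\Delta)$ is connected, and is a Borel subgroup of $H$ containing $g_i$. After conjugating $x$, we may therefore identify $\tX^\Delta$ near $x$ with a variety $\tX_H$, compatibly with $\nu$.

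Since $\deg_x\mu<0$ for all admissible $\mu\neq0$, the group $H$ is semisimple and $x\in\tX_H^\sst$. The characters $\theta_i$ remain generic, because each fundamental coweight of $H$ is proportional to a $W$-conjugate of one of $G$. The simply connected cover $H'$ of $H$ satisfies (H). Let $T'\to T$ be the isogeny of maximal tori. After lifting the $t_i$ to $T'$, we have $\tX_H=\tX_{H'}$.

The variety $J=\{(t,y,\xi)\in T\times S\times\PP^{n-1}\mid\langle\xi,t-\sigma(y)\rangle=0\}$ is smooth, and near our point
\[
I^\Delta=\tX_H^\sst\times_TJ=\tX_{H'}^\sst\times_{T'}(T'\times_TJ).
\]
An isogeny of tori is a purely inseparable isogeny followed by an \'etale one. So $T'\times_TJ$ receives a universal homeomorphism from a smooth variety, namely a Frobenius twist of an \'etale cover of $J$. By induction, $I^\Delta$ is pure near our point. Also, the restriction $\psi^\Delta$ of $\psi$ to the fixed locus is not identically zero there, because $\nu$ is not locally constant on $\tX_H^\sst$ by Theorem~\ref{thm:stable}(2).

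\smallskip
\noindent\emph{Step 2: the normal directions.}
We claim that a moving vector $v\in T_x\tX$ in the kernel of the Hessian of $\langle\xi,\nu\rangle$ lies in $\fg_\ad\cdot x$. Such a vector is a critical point $x'$ with values in $k[\epsilon]/(\epsilon^2)$. By \eqref{eq:mult}, some element $\eta+\epsilon\eta_1$ is in the Lie algebra of the stabilizer of $x'$. This condition on $(v,\eta_1)$ is linear and $\Delta$-equivariant, so we may assume that $\eta_1$ is moving. Then $\eta_1$ is the bracket of $\eta$ with a moving element of $\fg_\ad$. After changing $v$ by a moving element of $\fg_\ad\cdot x$, we may assume that $\eta_1=0$. Now the vector field of $\eta$ vanishes at $x'$. This means that $\eta v=0$, so $v=0$. The claim is proved.

Let $V$ be a $\Delta$-stable complement to the moving part of $\fg_\ad\cdot x$ in the moving part of $T_x\tX$. The Hessian is nondegenerate on $V$. The dimension of $V$ is even: the Hessian is alternating if $p=2$, and it pairs distinct weight spaces if $p$ is odd.

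As $\Delta$ is linearly reductive, there are equivariant \'etale coordinates at $x$. Let $\mathcal S$ be the coordinate subvariety with tangent space $T_x\tX^\Delta\oplus V$. The map $G_\ad\times\mathcal S\to\tX$ is smooth at $(1,x)$ and $\psi$ is invariant, so we may replace $\tX$ by $\mathcal S$. The derivatives of $\psi$ in the directions of $V$ have nontrivial weights, so they vanish on the fixed locus. By the Morse lemma with parameters, which holds in all characteristics for a nondegenerate Hessian \cite[XV, \S1.3]{SGA7}, the hypersurface is given \'etale locally by
\[
\psi^\Delta+u_1v_1+\dots+u_sv_s=0 .
\]
It is pure by Step 1 and Lemma~\ref{lem:cayley}(2).
\end{proof}

\section{Rational points}\label{sec:points}

In this section we isolate one component of a character variety inside the cohomology of the stable locus, and then prove the theorems of the introduction.

\subsection{Compatibility with the decomposition theorem}\label{ss:decomp}
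Let $G$ be semisimple and satisfy (H), and let $\theta$ be generic. Let $X$ be the affine variety of tuples $(g_0,\dots,g_r)$ with product $1$ such that the semisimple part of $g_i$ is conjugate to $t_i$. Let $M$ be its image in $G^{r+1}\git G$. The geometric quotient $\tM=\tX_{t_0}^\sst/G$ is the coarse space of $\fX_{t_0}^\sst$, and the natural map $\pi\colon\tM\to M$ is projective. By Section~\ref{sec:stable} and \S\ref{ss:conv}, $\tM$ is pure and equidimensional of dimension $2D$. So $K=\pi_*\La$ is a pure complex. The class $\omega$ defines a map $K\to K[2](2)$.

\begin{lem}\label{lem:commute}
Every Frobenius invariant endomorphism $\varepsilon$ of $K$ commutes with $\omega$.
\end{lem}

\begin{proof}
Let $\Sigma=\tM\times_M\tM$, and let $\omega_1,\omega_2$ be the two pullbacks of $\omega$. As $\tM$ is rationally smooth, $\End K$ is the Borel--Moore homology group $H_{4D}^{BM}(\Sigma)(-2D)$; see \cite[\S8.6]{CG97}. The commutator is $\pm(\omega_1-\omega_2)\cap\varepsilon$.

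Choose a proper surjection $f\colon\Sigma'\to\Sigma$ with $\Sigma'$ smooth \cite{dJ96}. By cohomological descent, the kernel of $H_c^i(\Sigma)\to H_c^i(\Sigma')$ has weights $<i$. Dually, the class $\varepsilon$, which has the lowest possible weight, lies in the image of $f_*$. By the projection formula, it suffices to show that $f^*\omega_1=f^*\omega_2$.

These classes have weight $4$ in $H^2(\Sigma',\La)$. The kernel of restriction to a dense open subset is spanned by divisor classes, which have weight $2$. Pullback by a finite flat cover is injective. We may therefore check the equality at geometric generic points of $\Sigma'$.

Such a point gives two tuples in $X$ with the same image in $M$. By the Hilbert--Mumford theorem, each is joined by a map $\A^1\to X$ to a point of the unique closed orbit over this image. By (W1), $\omega$ comes from $[X/G]$. The equality follows from homotopy invariance.
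\end{proof}

\subsection{Components of character varieties}
We return to a reductive group $G$. We normalize $IC_Z$ to be generically $\La$, in degree $0$.

\begin{thm}\label{thm:component}
Assume {\rm(H)}. Let $Z^\circ$ be a connected component of $M_\bC^\irr$, with closure $Z$, and put $d=\sum_i\dim C_i-2\dim G_\der$.
\begin{enumerate}
\item $Z$ is irreducible of dimension $d$. The Frobenius eigenvalues on $IH_c^*(Z)$ are of the form $\zeta Q^j$, and the number $b_j$ of those with exponent $j$ satisfies $b_j=b_{d-j}$.
\item Suppose that $G$ is split over $\F_Q$ and that the semisimple part of each $C_i$ meets $T(\F_Q)$. Then the orbit of $Z$ under the Frobenius of $\F_Q$ has small cardinality.
\item Suppose that $Z$ is defined over $\F_q$, for some $\F_q$-structure on $G$. Then $Z(\F_q)\ne\emptyset$. If moreover $Z=Z^\circ$, then $|Z(\F_q)|\equiv1\pmod q$.
\end{enumerate}
\end{thm}

\begin{proof}
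Let $t_i\in T$ represent the semisimple part of $C_i$. There are elements $z_i$ of the connected center, with product $1$, such that $z_it_i\in G_\der$. Their possible choices form a torsor under a finite diagonalizable group of small order. In the situation of (2) they are therefore rational over an extension of small degree. Translating by the $z_i$, we reduce (1) and (2) to the case where $G$ is semisimple. We then use the notation of \S\ref{ss:decomp}.

The irreducible tuples are the stable points of $X$ \cite{Ri88, BMR05}. They form the preimage $X^\irr$ of an open subset $M^\irr$ of $M$, which is the coarse space of $[X^\irr/G]$ up to a universal homeomorphism. An irreducible tuple has no nonzero admissible cocharacter, so it is semistable for every choice of flags. Hence $K|_{M^\irr}$ is the direct image from $[X^\irr/G]$ of the restriction of $\mathcal S_0\boxtimes\dots\boxtimes\mathcal S_r$, where $\mathcal S_i$ is the direct image of $\La$ under $\tG_{t_i}\to G$.

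By Springer theory for the centralizer of $t_i$ \cite{BM81, Lu84}, the complex $IC_{\overline C_i}[\dim C_i-2N]$ is an equivariant direct summand of $\mathcal S_i$. Put
\[
2b=\sum_i(2N-\dim C_i)=2D-d.
\]
Remove from $M^\irr$ the closed set where some $g_i$ lies in $\overline C_i\setminus C_i$. On the remaining open set, $\La_{Z^\circ}[-2b]$ is a direct summand of $K$. It is indecomposable, so by the decomposition theorem it is a shifted simple perverse sheaf. Hence $Z$ is irreducible, $IC_Z$ is constant on $Z^\circ$, and $IC_Z[-2b]$ is geometrically a direct summand of $K$.

By relative hard Lefschetz \cite[5.4.10]{BBD82} and Deligne's criterion \cite{De68}, $K$ is the sum of its shifted perverse cohomology sheaves over the finite field. Taking an isotypic component, we get a Frobenius invariant idempotent $\varepsilon$ of $K$ with image $IC_Z[-2b]\otimes E$. Here $E\neq0$ is a Frobenius module, pure of weight $2b$. By Lemma~\ref{lem:commute} and Theorem~\ref{thm:stable}(1),
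\begin{equation}\label{eq:CHL}
\varepsilon H_c^*(\tM)=IH_c^*(Z)\otimes E\quad\text{is Lefschetz with center }D.
\end{equation}
The top degree of $IH_c^*(Z)$ is a line with eigenvalue $Q^{\dim Z}$, and all other degrees have smaller weights. It follows that the eigenvalues on $E$ are of the form $\zeta Q^b$, that those on $IH_c^*(Z)$ are of the form $\zeta Q^j$, and that $b_j=b_{d-j}$.

The smallest exponent is thus $d-\dim Z$, and it occurs once. It is nonnegative, since $IH_c^*(Z)$ is a subquotient of the compactly supported cohomology of a smooth alteration of $Z$. On the other hand, counting equations gives $\dim Z\ge d$. This proves (1), and shows that $b_0=1$ and $b_j=0$ for $j<0$.

In (2), suppose that the orbit of $Z$ has $s$ elements. Frobenius permutes the corresponding $s$ isotypic components of a perverse cohomology sheaf of $K$ cyclically. So some nonempty set of eigenvalues on $H_c^*(\tM)$ is stable under multiplication by the $s$th roots of unity. By Theorem~\ref{thm:stable}(3), $s$ is small.

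In (3), let $F$ be the Frobenius of $\F_q$. Applying (1) to a power of $F$, we see that $F$ has exactly one eigenvalue $\zeta_0$ on $IH_c^*(Z)$ which is a root of unity. All the others are $q$ times algebraic integers. The trace formula gives
\[
\sum_{z\in Z(\F_q)}\operatorname{tr}(F,IC_{Z,z})\equiv\pm\zeta_0\pmod q
\]
in the ring of algebraic integers. The sum is therefore nonzero, and $Z(\F_q)\ne\emptyset$.

Finally suppose that $Z=Z^\circ$, so that $IC_Z=\La$. By (W1), $\omega$ descends to $M^\irr$, and it acts in \eqref{eq:CHL} through a class $\omega_Z\in H^2(Z,\La(2))$. Choose the form $\sum_\alpha\alpha^2$, summed over the roots, in the definition of $\omega$. Then $\omega_Z$ depends only on the image of the tuple in $G_\ad$ and is $F$-invariant. The operator $\omega_Z^{d/2}$ maps the $\zeta_0$-eigenline onto $H_c^{2d}(Z)$. So this line lies in the even degree $d$, and $\zeta_0=1$. The congruence follows.
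\end{proof}

\subsection{Proof of the descent theorem}\label{ss:descent}
In Theorem~\ref{thm:main}, (1) implies (2) trivially, and (2) implies (3) by the Lang--Weil estimate. Assume (3). Let $F$ be the Frobenius of $G$ over $\F_q$, and let $x\in X_\bC$ be fixed by $F^a$.

\smallskip
\noindent\emph{Step 1: an irreducible tuple in a Levi subgroup.}
The closed orbit in the closure of $G\cdot x$ is $F^a$-stable, so it has an $F^a$-fixed point by Lang's theorem. We may thus assume that $G\cdot x$ is closed. Let $S$ be an $F^a$-stable maximal torus of the centralizer of $x$, and let $L=Z_G(S)$. This is an $F^a$-stable Levi subgroup, and $x$ is an irreducible tuple in $L$ \cite{Ri88}, \cite[\S3]{BMR05}. The group $L$ satisfies (H).

\smallskip
\noindent\emph{Step 2: descent of the Levi subgroup.}
Choose $T$ to be $F$-stable, and write $q\tau$ for the action of $F$ on $X_*(T)$. The group $\mathcal W=W\rtimes\langle\tau\rangle$ has small order. Choose an $F^a$-stable maximal torus $yTy^{-1}$ of $L$, and let $w\in W$ be the class of $y^{-1}F^a(y)$. Then $w\tau^a$ preserves the root system of $L_0=y^{-1}Ly$.

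Since $a$ is prime to $|\mathcal W|$, some power $w'\tau$ of $w\tau^a$ satisfies $(w'\tau)^a=w\tau^a$. Choose $y'$ such that $y'^{-1}F(y')$ represents $w'$. Then $y'L_0y'^{-1}$ and $y'Ty'^{-1}$ are $F$-stable, and $y'^{-1}F^a(y')$ represents $w$. By Lang's theorem in $T$, we can multiply $y$ by an element of $T$ so that $y^{-1}F^a(y)=y'^{-1}F^a(y')$. Then $y'y^{-1}$ is fixed by $F^a$. After conjugating $x$ by this element, we may assume that $L$ is $F$-stable. We now let $T$ denote an $F$-stable maximal torus of $L$, and change $\tau$ and $\mathcal W$ accordingly.

\smallskip
\noindent\emph{Step 3: descent of the component.}
Let $C_i'$ be the class in $L$ of the $i$th entry of $x$, and let $t_i\in T$ represent its semisimple part. The class of $t_i$ in $G$ is $F$-stable, so $t_i^q=\gamma_i(t_i)$ for some $\gamma_i\in\mathcal W$. It follows that $T$ is split and all $t_i$ are rational over the extension of $\F_q$ of small degree $|\mathcal W|$.

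Let $Z\subset L^{r+1}\git L$ be the closure of the connected component of $M_{\bC'}^\irr$ which contains the image of $x$. By Theorem~\ref{thm:component}(2), the orbit of $Z$ under $F$ has small cardinality. This cardinality divides $a$, because $F^a$ fixes $x$. So $Z$ is $F$-stable.

By Theorem~\ref{thm:component}(3), $Z$ has an $F$-fixed point. It corresponds to an $F$-stable closed $L$-orbit of tuples in $\prod_i\overline{C_i'}$ with product $1$. By Lang's theorem this orbit has an $F$-fixed point. Since $\overline{C_i'}\subset\overline C_i$, that point lies in $X_\bC(\F_q)$. This proves Theorem~\ref{thm:main}. Corollary~\ref{cor:main} is the case $\bC=(C_3^{-1},C_1,C_2)$. \qed

\section{Examples and discussions}\label{sec:disc}

In this section we show that two restrictions in Theorem~\ref{thm:main} are needed, give a sample application, and list what remains open.

\subsection{Two examples}\label{ss:examples}

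\begin{example}
Let $C$ be the regular unipotent class of $SL_2$ in characteristic $2$. Its elements are the involutions. A product of two of them lies in $C$ exactly when they are distinct and commute. So $a_{CC}^C(q)=q-2$, which vanishes only for $q=2$. Thus Theorem~\ref{thm:main} fails for classes in place of their closures.
\end{example}

\begin{example}
Let $G=Sp_4$ and let $q$ be odd. For $i=1,2$, let $C_i$ be the semisimple class with eigenvalues $\lambda_i,\lambda_i^{-1},1,1$, where $\lambda_i\in\F_q\setminus\{0,\pm1\}$. For $g_i\in C_i(\F_q)$, the image $V_i$ of $g_i-1$ is a symplectic plane. Let $\iota\colon V_1\oplus V_2\to\F_q^4$ be the sum map, and let $\iota^*$ be its symplectic adjoint. Then
\[
g_2-g_1^{-1}=\iota\circ\big((1-g_1^{-1})\oplus(g_2-1)\big)\circ\iota^*.
\]
Taking determinants in symplectic bases, we get
\[
\det(g_1g_2-1)=\delta\cdot(\det\iota)^2,\qquad\delta=\prod_{i=1}^2(2-\lambda_i-\lambda_i^{-1}).
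\]
The map $C_1\times C_2\to T/W=\A^2$ given by the product is dominant. Indeed, the pairs in a Levi subgroup $GL_2$ with determinants $\lambda_1$ and $\lambda_2^{\pm1}$ give two distinct curves in its image.

So, after enlarging $q$, there is a regular semisimple class $C_3\subset C_1C_2$ over $\F_q$ on which $\delta\det(g-1)$ is a nonsquare. Then $a_{C_1C_2}^{C_3}(q^a)$ vanishes for all odd $a$, but not for all $a$. Thus solvability over $\overline\F_q$ does not imply solvability over $\F_q$.
\end{example}

\subsection{An application}
Theorem~\ref{thm:main} turns asymptotic arguments into statements for every $q$. Here is one instance.

\begin{cor}
Let $G$ be almost simple over $\overline\F_q$ and satisfy {\rm(H)}. Let $C$ be a semisimple class defined over $\F_q$ such that $C^m$ is Zariski dense in $G$. Then every semisimple element of $G(\F_q)$ is a product of $3m$ elements of $C(\F_q)$.
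\end{cor}

\begin{proof}
By the Lang--Weil estimate, the density of $C(\F_{q^a})^m$ in $G(\F_{q^a})$ is bounded away from zero as $a\to\infty$. The least degree of a nontrivial character of $G(\F_{q^a})$ tends to infinity. So by Gowers' argument \cite{NP11}, the cube of this set is all of $G(\F_{q^a})$ for large $a$. Take $a$ to be a large prime, and apply Theorem~\ref{thm:main} to the class of $g^{-1}$ and $3m$ copies of $C$, where $g$ is the given element.
\end{proof}

\subsection{Further directions}
The restriction on $p$ in (H) was used only for the isomorphism $\fg^*\cong\fg_\ad$ in Proposition~\ref{prop:pure}. We have not been able to remove it.

\begin{conjecture}
Theorem~\ref{thm:main} also holds in characteristic $2$ for types $B,C,F$, and in characteristic $3$ for type $G$.
\end{conjecture}

We close with three questions.
\begin{enumerate}
\item Can the action of Frobenius on the components of $M_\bC^\irr$ be described by explicit power residue symbols, as in the example for $Sp_4$? Together with a solution of the Deligne--Simpson problem for $G$, this would give a closed criterion for the nonvanishing of $a_{C_1C_2}^{C_3}(q)$.
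\item Is there an absolute constant $q_0$ such that Theorem~\ref{thm:main} holds for arbitrary classes, without closures, when $q\ge q_0$?
\item Is there an analogue of Theorem~\ref{thm:main} for the Suzuki and Ree groups?
\end{enumerate}

\begin{thebibliography}{GKNW24}

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque {\bf100} (1982).

\bibitem[BLST18]{BLST18} R.~Bezrukavnikov, M.~Liebeck, A.~Shalev and P.~H.~Tiep, \emph{Character bounds for finite groups of Lie type}, Acta Math. {\bf221} (2018).

\bibitem[BM81]{BM81} W.~Borho and R.~MacPherson, \emph{Repr\'esentations des groupes de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes}, C. R. Acad. Sci. Paris {\bf292} (1981).

\bibitem[BMR05]{BMR05} M.~Bate, B.~Martin and G.~R\"ohrle, \emph{A geometric approach to complete reducibility}, Invent. Math. {\bf161} (2005).

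\bibitem[CB04]{CB04} W.~Crawley-Boevey, \emph{Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity}, Publ. Math. IH\'ES {\bf100} (2004).

\bibitem[CG97]{CG97} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[dCM20]{dCM20} M.~A.~de Cataldo and D.~Maulik, \emph{The perverse filtration for the Hitchin fibration is locally constant}, Pure Appl. Math. Q. {\bf16} (2020).

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES {\bf83} (1996).

\bibitem[De68]{De68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES {\bf35} (1968).

\bibitem[Deo85]{Deo85} V.~Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. {\bf79} (1985).

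\bibitem[FH59]{FH59} H.~Farahat and G.~Higman, \emph{The centres of symmetric group rings}, Proc. Roy. Soc. London A {\bf250} (1959).

\bibitem[GHM21]{GHM21} E.~Gorsky, M.~Hogancamp and A.~Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, arXiv:2103.01212.

\bibitem[GKNW24]{GKNW24} S.~Giannini, M.~Kamgarpour, G.~Nam and B.~Whitbread, \emph{Counting points on generic character varieties}, arXiv:2409.04735.

\bibitem[Go00]{Go00} R.~Gow, \emph{Commutators in finite simple groups of Lie type}, Bull. London Math. Soc. {\bf32} (2000).

\bibitem[GT24]{GT24} R.~Guralnick and P.~H.~Tiep, \emph{An extension of Gow's theorem}, arXiv:2404.05986.

\bibitem[He78]{He78} W.~Hesselink, \emph{Uniform instability in reductive groups}, J. Reine Angew. Math. {\bf303/304} (1978).

\bibitem[HL14]{HL14} D.~Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.

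\bibitem[HLRV11]{HLRV11} T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. {\bf160} (2011).

\bibitem[HRV08]{HRV08} T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. {\bf174} (2008).

\bibitem[Ke78]{Ke78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. {\bf108} (1978).

\bibitem[Ki84]{Ki84} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.

\bibitem[KR21]{KR21} A.~Kannan and C.~Ryba, \emph{Stable centres II: finite classical groups}, arXiv:2112.01467.

\bibitem[Le13]{Le13} E.~Letellier, \emph{Character varieties with Zariski closures of $GL_n$-conjugacy classes at punctures}, arXiv:1309.7662.

\bibitem[LO08]{LO08} Y.~Laszlo and M.~Olsson, \emph{The six operations for sheaves on Artin stacks I, II}, Publ. Math. IH\'ES {\bf107} (2008).

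\bibitem[M14]{M14} P.-L.~M\'eliot, \emph{Partial isomorphisms over finite fields}, arXiv:1303.4313.

\bibitem[Ma69]{Ma69} A.~M.~Macbeath, \emph{Generators of the linear fractional groups}, Proc. Sympos. Pure Math. {\bf12} (1969).

\bibitem[Mat69]{Mat69} H.~Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. {\bf2} (1969).

\bibitem[Me19]{Me19} A.~Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem[NP11]{NP11} N.~Nikolov and L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. {\bf13} (2011).

\bibitem[Ol15]{Ol15} M.~Olsson, \emph{Fujiwara's theorem for equivariant correspondences}, J. Algebraic Geom. {\bf24} (2015).

\bibitem[Ri88]{Ri88} R.~W.~Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. {\bf57} (1988).

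\bibitem[RR84]{RR84} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. {\bf36} (1984).

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. {\bf340}, Springer, 1973.

\bibitem[Su26]{Su26} T.~Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[WW18]{WW18} J.~Wan and W.~Wang, \emph{Stability of the centers of group algebras of $GL_n(q)$}, arXiv:1805.08796.

\end{thebibliography}

\end{document}
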